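\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\B}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\conv}{conv}

\title{Thick trace at infinity\\ for first-passage percolation on $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Coupier, Flammant and Tran proved that the hyperbolic Radial Spanning Tree has no thin subtree: every infinite subtree reaches a set of directions of positive measure. We establish this property for the tree of geodesics of first-passage percolation on $\Z^d$ with exponential weights, for every $d\ge2$ and without any assumption on the limit shape. Almost surely, every infinite subtree contains all but finitely many lattice points of an open cone. Hence, in the Richardson competition model with equal rates, a type which survives occupies a positive fraction of the lattice. In dimension $2$, no direction is reached by three infinite paths. The main tool is a way to accelerate a randomly chosen geodesic, by the order of its fluctuations, at a bounded cost in probability.
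\end{abstract}

\section{Introduction}

A rooted tree drawn in space is \emph{straight} when the descendants of a remote vertex are seen from the root under a small angle. This notion comes from first-passage percolation (FPP) \cite{Newman}. Howard and Newman \cite{HN} showed that it has two consequences:

\medskip\noindent
(A) every infinite path has an asymptotic direction;

\noindent
(B) every direction is reached by an infinite path.

\medskip\noindent
These do not tell how the directions are shared between subtrees. A subtree might be \emph{thin}: infinite, yet reaching only a negligible set of directions. Coupier, Flammant and Tran \cite{CFT} excluded thin subtrees for the hyperbolic Radial Spanning Tree, in any dimension. In the plane this forbids three infinite paths with a common direction, a property which they conjectured for most straight planar trees.

For geodesic trees in flat space, the results known to us are planar. Three geodesics with a common direction were excluded by Coupier \cite{Coupier} for exponential last-passage percolation, by Busani \cite{Busani} for the directed landscape, and very recently by Janjigian, Rassoul-Agha and Sepp\"al\"ainen \cite{JRS} for last-passage percolation with general weights. These proofs rely on the ordering of planar paths.

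The question is also natural for competing infections. Two types with equal rates can coexist on $\Z^d$ \cite{HP,GM,Hoffman}, and Gou\'er\'e \cite{Gouere} described their territories when the sources are far apart. These results leave room for a type which survives with density zero.

In this paper we exclude thin subtrees for FPP with exponential weights on $\Z^d$, for all $d\ge2$ (Theorem \ref{main}). As in \cite{CFT}, we thicken a subtree by a modification far from the root and conclude by martingale convergence. In hyperbolic space a modification of bounded size suffices. On $\Z^d$, a thin subtree may lag behind its neighbours by the order of the fluctuations of the passage time. This order is unbounded and unknown. Moreover, the subtree points in a random direction, where the limit shape could a priori be degenerate.

The proof has three ingredients.
\begin{enumerate}
\item If a piece of geodesic is faster than a typical crossing between the same regions, then the information which selected it can be used to make it faster still. This can be done without changing the rest of the geodesic (Lemma \ref{acc}).
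\item If fluctuations stopped growing over many scales, the place of such an acceleration could be read from the resulting configuration, which would create more entropy than the acceleration costs. This yields a doubling property, uniform over directions and scales. From it we deduce the regularity of the limit shape and estimates at the exact scale of fluctuations (Proposition \ref{reg}).
\item A direction carries a bounded amount of information per scale. So any infinite path, however it is chosen, has scales at which it can capture its neighbours at a bounded cost.
\end{enumerate}

Several ideas come from earlier work. The first ingredient combines F\"ollmer's drift (see \cite{Lehec}) with Meyer's time change \cite{Meyer}, and its use of concavity is in the spirit of \cite{PV}. Cutting paths into steps defined by mean passage times is due to Alexander \cite{Alexander}. Inequality \eqref{engulf} is a form of the engulfing property of Monge--Amp\`ere theory \cite{GH}. It implies that the limit shape is strictly convex and differentiable, which was proved for $d=2$ in \cite{OpenAI}. Multiscale fluctuation estimates were developed in \cite{BSS,ABR} for rotation invariant models, whose limit shape is a ball.

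Section \ref{s2} contains notations and first estimates, and Section \ref{s3} the main results. These are proved in Section \ref{s4} from Lemma \ref{acc} and Proposition \ref{reg}. Lemma \ref{acc} is proved in Section \ref{s5}, and Proposition \ref{reg} in Sections \ref{s6} and \ref{s7}.

\section{First-passage percolation and notations}\label{s2}

\textbf{The geodesic tree.} Let $d\ge2$ and let $(\omega_e)$ be independent exponential variables of mean $1$ on the edges of $\Z^d$. The passage time $T(x,y)$ is the least weight of a path from $x$ to $y$. It is extended to $\R^d$ by taking integer parts. The limit $g(x)=\lim_n T(0,nx)/n$ is a norm, and $\E T(0,x)\ge g(x)$ on $\Z^d$. Put $X(x,y)=T(x,y)-g(y-x)$. The bounds of Kesten \cite{Kesten} and Alexander \cite{Alexander} give
\begin{equation}\label{KA}
\P\big(\exists\, x,y:\ g(x),g(y)\le R,\ |X(x,y)|>R^{2/3}\big)\le Ce^{-R^c}.
\end{equation}

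Fix a finite nonempty source $S\subset\Z^d$ and set $\tau(x)=T(S,x)$. Geodesics are a.s. unique, so those starting from $S$ form a forest, which is a tree if $S=\{0\}$. Its infinite paths starting from $S$ are called \emph{rays}. A ray $(x_n)$ has direction $\xi\in\Sigma:=\{g=1\}$ if $x_n/g(x_n)\to\xi$. Following \cite{CFT}, $\D(x)$ is the set of descendants of $x$, including $x$. Its \emph{trace at infinity} $\D^\infty(x)$ is the set of directions of the rays through $x$.

We think of $x$ as infected at time $\tau(x)$. Each edge $e$ carries a clock, which starts when its first endpoint (its \emph{tail}) is infected and rings $\omega_e$ later. Let $(\F_\theta)$ be the filtration of the clocks. Lack of memory gives the \emph{restart property}: after a stopping time, the infection dominates a fresh one started from any infected vertex chosen at that time. This remains true if sources are activated at different deterministic times.

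\medskip\noindent
\textbf{Slopes and windows.} A \emph{slope} is an element of $\B=\{\rho:\rho\cdot x\le g(x)\ \forall x\}$. The function $g_\rho(x)=g(x)-\rho\cdot x$ is nonnegative, convex and positively homogeneous. The $\rho$-\emph{cost} of a path from $x$ to $y$ is its weight minus $\rho\cdot(y-x)$. Let $T_\rho(A,B)$ be the least $\rho$-cost from $A$ to $B$, and
\[
\varphi_\rho(y)=\E\,T_\rho(0,y)^+,\qquad y\in\Z^d .
\]
This function is subadditive. For slopes $\rho,\rho'$ and $0\le\eps\le1/2$,
\begin{equation}\label{phi}
g_\rho\le\varphi_\rho\le2|\cdot|_1,\qquad
\varphi_\rho\le g_\rho+\varphi_{\rho'},\qquad
\tfrac12\varphi_\rho\le\varphi_{(1-\eps)\rho}\le\varphi_\rho+\eps g .
\end{equation}
Note also that $T_{(1-\eps)\rho}=(1-\eps)T_\rho+\eps T$, and likewise for $g$.

For a \emph{level} $r\ge2$, let $\Gamma_\rho(r)$ be the connected component of $0$ in $\{y\in\Z^d:\varphi_\rho(y)\le r\}$, and
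\[
W_\rho(r)=\conv\big(\Gamma_\rho(r)-\Gamma_\rho(r)\big),\quad
\ell_\rho(r)=\sup_{\Gamma_\rho(r)}g,\quad
s_\rho(t)=\min\{r\ge2:\ell_\rho(r)\ge t\}.
\]
Thus $s_\rho(t)$ measures fluctuations at distance $t$. We omit $\rho$ when it is clear. Concatenation gives $\Gamma(r)+\Gamma(r')\subset\Gamma(r+r')$. Hence $kW(r)\subset W(kr)$ and $\ell(kr)\ge k\ell(r)$ for integers $k\ge1$. Constants $c,C$ may depend on $d$ and on parameters fixed earlier, but never on the slope or the level.

\begin{lemma}\label{basic}
There is $q>0$ such that the following holds for every slope.
\begin{itemize}
\item[(i)] $\P(T_\rho(0,y)>\lambda\varphi(y))\le Ce^{-c\lambda}$ and $\P(T_\rho(0,y)\ge\varphi(y)/2)\ge2q$.
\item[(ii)] If $A,B$ are finite and $\varphi(b-y)\le h$ for all $y\in B$, then
\[
\P(T_\rho(A,b)\le u+\lambda h)\ge(1-1/\lambda)\,\P(T_\rho(A,B)\le u).
\]
The symmetric statement holds at the starting end.
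\item[(iii)] For $S=\{0\}$, let $V_\theta=\max\{\rho\cdot x:\tau(x)\le\theta\}-\theta$ and $Z_\rho(t)=\sup_{\theta\le t}V_\theta$. If $t\le\ell(r)$, then $\E V_t\le0$, $\E(V_t^-)^2\le Cr^2$ and $\P(Z_\rho(t)>\lambda r)\le C/\lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The passage time is concave in the weights. So $G(u)=\P(T_\rho(0,y)>u)$ is log-concave, by Pr\'ekopa's theorem \cite{Prekopa} in finite boxes and a limit. Since $\E T_\rho(0,y)\ge0$, Markov's inequality gives $G(-2\varphi(y))\ge1/2$ and $G(4\varphi(y))\le1/4$. The exponential tail follows, and the Paley--Zygmund inequality gives the second bound.

(ii) Activate each $x\in A$ at time $\rho\cdot x$. Restart at the first time that some $y\in B$ is infected no later than $\rho\cdot y+u$, and use Markov's inequality.

(iii) Given $\F_\theta$, the increment $V_{\theta+u}-V_\theta$ dominates a copy of $V_u$. So $\E V_u$ is superadditive, and it is nonpositive by the shape theorem. Let $\lambda r<u\le\ell(r)$. By connectedness, $\Gamma(r)$ contains a point $y$ with $u-\lambda r-1\le g(y)\le u-\lambda r$. If $T_\rho(0,y)\le\lambda r$, then $V_u\ge-(\lambda+2)r$. As $V_u\ge-u$, (i) gives $\E(V_u^-)^2\le Cr^2$. Hence $\E|V_t|\le Cr$ and $V_\theta\le\E[V_t|\F_\theta]+Cr$ for $\theta\le t$. Apply Doob's inequality.
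\end{proof}

\begin{lemma}\label{box}
There is $C_0\ge1$ such that, if $\Gamma(r)$ is finite, some $x_r\in\Z^d\cap C_0W(r)$ satisfies $(x_r+3W(r))\cap\Z^d\subset\Gamma(C_0r)$.
\end{lemma}

\begin{proof}
Choose $v_1,\dots,v_d\in\Gamma(r)$ with the largest absolute determinant. In this basis, the points of $\Gamma(r)$ have coordinates in $[-1,1]$. Let $c_i:[0,1]\to\R^d$ be a lattice path from $0$ to $v_i$ in $\Gamma(r)$, extended by $c_i(t+1)=c_i(t)+v_i$. The map $(t_i)\mapsto\sum c_i(t_i)$ is a bounded continuous perturbation of a linear isomorphism, so it is onto by Brouwer's theorem.

Hence every lattice point of $3W(r)$ equals $\sum(n_iv_i+p_i)+w$, with integers $|n_i|\le d+6$, $p_i\in\Gamma(r)$ and $|w|_1\le d$. Adding $x_r=(d+6)\sum v_i$ turns it into a sum of boundedly many elements of $\Gamma(r)$.
\end{proof}

Lemma \ref{basic}(ii), with starting point $-x_r$, then gives for $h>0$
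\begin{equation}\label{gain}
\P\big(T_\rho(3W(r)\cap\Z^d,3W(r)\cap\Z^d)\le-2C_0r-h\big)\le2\,\P\big(Z_\rho(C\ell(r))\ge h\big).
\end{equation}

\noindent
\textbf{Tiles, steps and lucky paths.} Let $\delta\le\delta_0$, where $\delta_0$ is a small constant. We take $\delta=\delta_0$ unless otherwise stated. Let $r\ge2/\delta$, with $\Gamma(2r)$ finite. Choose a parallelepiped $P$ with $P-P\subset W(\delta r)\subset C(P-P)$, and partition $\Z^d$ into \emph{tiles} by a grid of translates of $P$. Fix a vertex in each tile, and write $[x]$ for the one in the tile of $x$. Set
\[
x^*=x_{\delta r},\qquad u(x,y)=\varphi\big([y]-[x]+2x^*\big).
\]
A path from $x$ to $y$ is \emph{lucky} if its cost is at most $\frac12\min(u(x,y),r)-\frac r4$.

A path is cut into successive \emph{steps} and a remainder, as follows. The step starting at $x$ ends at the first vertex $y$ at which $u(x,y)>r$ or the cost since $x$ is at most $-r$. Every step costs at least $-2r$, and the remainder at least $-r$. A step which is not lucky costs more than $r/4$.

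\begin{lemma}\label{tile}
(i) If $u(x,p)\le r$ at all vertices $p$ of a path from $x$, except perhaps the last, then all its vertices satisfy $p-x+3x^*\in\Gamma(2r)$. In particular $p-x\in W(2r)$.

(ii) If $Q,Q'$ are the tiles of $x,y$, then $\P\big(T_\rho(Q,Q')\ge u(x,y)/2-r/8\big)\ge q$.
\end{lemma}

\begin{proof}
(i) The vector $p-x+3x^*$ is the sum of $[p]-[x]+2x^*$ and an element of $x^*+2W(\delta r)$. So $\varphi(p-x+3x^*)\le r+C_0\delta r+2\le2r$ along the path, which starts at $3x^*\in\Gamma(2r)$.

(ii) Apply Lemma \ref{basic}(ii) at both ends, with the points $[x]-x^*$ and $[y]+x^*$, and then Lemma \ref{basic}(i). The complementary probability is at most $(1-2q)(1-16C_0\delta)^{-2}\le1-q$.
\end{proof}

\section{Main results}\label{s3}

We say that a subset of $\Z^d$ \emph{contains a cone} if it contains all but finitely many lattice points of a nonempty open cone with apex $0$.

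\begin{theorem}\label{main}
Consider FPP with exponential weights on $\Z^d$, $d\ge2$, from any finite source. Almost surely, for every vertex $x$, either $\D(x)$ is finite or it contains a cone. In the second case $\D^\infty(x)$ has nonempty interior, and it is the closure of its interior.
\end{theorem}

The usual description of rays on $\Z^d$ assumes that the limit shape is curved \cite{Newman}. We make no such assumption, so we have to prove the following along the way.

\begin{theorem}\label{second}
The set $\{g\le1\}$ is strictly convex and has a $C^1$ boundary. Properties (A) and (B) hold a.s. For each deterministic $\xi\in\Sigma$, there is a.s. exactly one ray with direction $\xi$.
\end{theorem}

\noindent
\textbf{Consequence for competition.} Let $\sigma$ be the law of $x/g(x)$ when $x$ is uniform in $\{g\le1\}$.

\begin{corollary}\label{dens}
Almost surely, whenever $\D(x)$ is infinite,
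\[
\lim_{t\to\infty}\frac{\#\{y\in\D(x):\tau(y)\le t\}}{\#\{y:\tau(y)\le t\}}=\sigma(\D^\infty(x))>0 .
\]
In the Richardson model with equal rates and finitely many initially infected sites, every surviving type a.s. contains a cone and has a positive asymptotic density.
\end{corollary}

\noindent
\textbf{Consequence in $\Z^2$.} The conjecture of \cite{CFT} holds for this tree.

\begin{corollary}
If $d=2$ and $S=\{0\}$, a.s. no direction is reached by three rays.
\end{corollary}

\begin{proof}
We argue as in \cite{CFT}. Among three rays with direction $\xi$, one is eventually trapped between the other two. The subtree of a remote vertex of this ray is infinite and has trace $\{\xi\}$, contrary to Theorem \ref{main}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s4}

\subsection{Global strategy}

The first of our two key statements describes the geometry at the scale of fluctuations. For $\rho\in\partial\B$, define the cap $\CC_\rho(t)=\{x:g(x)\le t,\ g_\rho(x)\le s_\rho(t)\}$.

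\begin{proposition}\label{reg}
There are constants $0<\alpha<\beta<1$, $C_*\ge1$ and $c_*>0$ with the following properties.
\begin{itemize}
\item[(i)] For all $\rho\in\B$ and $r\ge2$, $\ell_\rho(2)\le C$ and $W_\rho(2r)\subset CW_\rho(r)$.
\item[(ii)] For $\rho\in\partial\B$ and $k,t\ge1$, $ck^\alpha\le s_\rho(kt)/s_\rho(t)\le Ck^\beta$ and $\CC_\rho(t)\subset W_\rho(Cs_\rho(t))$.
\item[(iii)] For $\rho,\rho'\in\B$, $x\in\R^d$ and $y\ne0$,
\begin{equation}\label{engulf}
g_{\rho'}(x)\le C_*\Big(g_\rho(x)+\frac{g(x)}{g(y)}\big(g_\rho(y)+g_{\rho'}(y)\big)\Big).
\end{equation}
\item[(iv)] If $t=g(v)\ge1$ and $g_\rho(v)=0$, then
\[
\P\big(\exists\,x,y\in c_*(\CC_\rho(t)-\CC_\rho(t)):\ |X(x,v+y)|>\lambda s_\rho(t)\big)\le Ce^{-c\lambda}.
\]
\end{itemize}
\end{proposition}

The second statement accelerates a lucky piece of geodesic. A \emph{section} is a set of vertices outside $S$, none an ancestor of another, such that membership of $z$ depends only on the sequence of vertices of the geodesic to $z$.

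\begin{lemma}[Acceleration]\label{acc}
Fix a slope, a level $r$, two tiles $Q,Q'$ and a section. Let $A$ be an event of positive probability, $0\le\theta_1<\theta_2\le\infty$ and $H\ge1$, with
\begin{equation}\label{info}
\P\big(\P(A|\F_{\theta_2})>e^H\,\P(A|\F_{\theta_1})\ \big|\ A\big)\le q/10 .
\end{equation}
Suppose that on $A$ we are given a vertex $z_A$ of the section and a lucky path $\pi$ from $Q$ to $Q'$. Assume that $\pi$ follows a branch of $\D(z_A)$ away from the source and is infected during $[\theta_1,\theta_2]$. Let $\eps>0$, $r\ge C(1+\eps)H$ and $K=\eps r/16$.

Then there are configurations $\omega^z\le\omega$, $z\in\Z^d$, with laws equivalent to $\P$, and an event $A'\subset A$ with $\P(A')\ge q\P(A)/2$, such that:
\begin{itemize}
\item[(a)] $\P(A'\cap\{\omega^z\in E\})\le e^{C(\eps+\eps^2)H}\,\P(E)$ for every $z$ and every event $E$.
\item[(b)] The clocks of $\omega^z$ and $\omega$ agree until time $\tau(z)$. A geodesic of $\omega^z$ from $S$ which avoids $z$ is a geodesic of $\omega$, with the same weights.
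\item[(c)] No infection time decreases by more than $K$. On $A'$, for $z=z_A$, the infection times of the endpoint of $\pi$ and of its descendants in $\omega$ decrease by exactly $K$.
\end{itemize}
\end{lemma}

Condition \eqref{info} holds with $\theta_1=0$ and $\theta_2=\infty$ as soon as $\P(A)\ge e^{-H}$.

We first deduce straightness. We then show that at many scales all rays with a given direction are within $Cs_\rho(t)$ of one another in cost. Finally we accelerate one of them by more than this amount.

\subsection{Straightness}

Suppose that a slope $\rho$ supports $\Sigma$ along a segment $[\xi_1,\xi_2]$ which is maximal in its line. By \eqref{engulf}, $g_{\rho'}(\xi_1)\le C_*g_{\rho'}(\xi_2)$ for all $\rho'\in\B$. So $x=\xi_2+(\xi_2-\xi_1)/C_*$ satisfies $\rho'\cdot x\le1$ for all $\rho'$, and $\rho\cdot x=1$. Maximality forces $\xi_1=\xi_2$. Exchanging points and slopes shows that each $\xi\in\Sigma$ has a unique supporting slope $\rho_\xi$. This proves the first sentence of Theorem \ref{second}.

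Write $s_\xi=s_{\rho_\xi}$, $\hat x=x/g(x)$ and $\Delta(\xi,\xi')=g_{\rho_\xi}(\xi')$. The function $\Delta$ is continuous and vanishes only on the diagonal. By \eqref{engulf}, it is symmetric and satisfies the triangle inequality, both up to constant factors. We shall also use
\begin{gather}
g_\rho(y-x)\le2g_\rho(y)+C_*g_\rho(x)\qquad\text{if }g(x)\le g(y)/C_*,\label{sub}\\
s_{\xi'}(t)\le C\,s_\xi(t)^{1-\beta}\big(s_\xi(t)+t\Delta(\xi,\xi')\big)^\beta .\label{harnack}
\end{gather}
For \eqref{sub}, take $\rho'$ with $g_{\rho'}(y-x)=0$. Then $g_\rho(y-x)=g_\rho(y)-g_{\rho'}(y)-g_\rho(x)+g_{\rho'}(x)$, and \eqref{engulf} bounds the last term.

For \eqref{harnack}, let $s=s_\xi(t)$ and $\lambda=1+t\Delta(\xi,\xi')/s$. Follow a path of $\Gamma_{\rho_\xi}(s)$ until $g$ reaches $t/\lambda$. On it $\varphi_{\rho_{\xi'}}\le Cs$, by \eqref{phi} and \eqref{engulf}. So $s_{\xi'}(t/\lambda)\le Cs$, and Proposition \ref{reg}(ii) concludes.

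\begin{lemma}\label{straight}
Almost surely, $\Delta(\hat y,\hat x)\le Cg(x)^{-1/3}$ for all but finitely many $x$ and all $y\in\D(x)$. Consequently (A) and (B) hold and traces are closed. If all rays with direction $\xi$ pass through $x$, then $\D(x)$ contains a cone around $\xi$, and $\D^\infty(x)$ is a neighbourhood of $\xi$. If none does, the complement of $\D(x)$ contains such a cone.
\end{lemma}

\begin{proof}
Let $t=g(x)$ be large and $y\in\D(x)$. By \eqref{KA}, $g(y)\ge t/2$. If $g(y)\le2kt$, then
\begin{equation}\label{bend}
g_{\rho_{\hat y}}(x)\le g(x)+g(y-x)-g(y)\le C(kt)^{2/3}.
\end{equation}
For general $y$, use the successive vertices at which $g$ exceeds $kt,k^2t,\dots$. This gives $\Delta(\hat y,\hat x)\le Ck\sum_{i\ge0}C^i(k^it)^{-1/3}$, which converges for large $k$.

So every ray has a direction. Also, if $y_n\to\infty$ and $\hat y_n\to\xi$, every subsequential limit of the geodesics to $y_n$ is a ray with direction $\xi$. The other assertions follow by compactness.
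\end{proof}

\subsection{Good scales}

Let $t_i=k^i$, with $k$ a large constant. For a ray $\gamma$, let $\gamma_i$ be its first vertex with $g\ge t_i$.

\begin{lemma}\label{good}
There are constants $k,C_1$ and, for each $J$, a deterministic map $\xi\mapsto\xi'$ from $\Sigma$ to a set of at most $C^J$ directions, with the following property. Almost surely, for all large $J$ and all $\xi$, at least half of the integers $j\in[J,2J)$ are \emph{good}. This means that, with $\rho=\rho_{\xi'}$ and $s_j=s_{\xi'}(t_j)$, any rays $\gamma,\tilde\gamma$ with direction $\xi$ satisfy:
\begin{itemize}
\item[(1)] $|T_\rho(\gamma_i,\tilde\gamma_{i+1})|\le C_1s_j$ for $i=j,j+1$;
\item[(2)] $g_\rho(p)\le C_1s_j$ and $|T_\rho(p,p')|\le C_1s_j$ for all vertices $p,p'$ of $\gamma$, in this order, lying in $\{t_j/2\le g\le2t_j\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $\beta'\in(\max(\beta,2/3),1)$ and an integer $L$ with $\beta'(L-1)>2L/3$. Let $\xi'$ be a nearest point to $\xi$ in a $k^{-2LJ}$-net of $\Sigma$. We shall take $k$ large, and then $\eta>0$ small.

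\medskip\noindent\textbf{Step 1: local fluctuations.} Fix $\xi'$. Call $(x,y)$ an $i$-\emph{pair} if $g(x)\in[t_i/2,2t_i]$, $g(y)\in[t_{i+1}/2,2t_{i+1}]$ and $g_\rho(x)+g_\rho(y)\le\eta t_i$. Let $Y_i\ge0$ be the least number such that
\begin{equation}\label{Y}
|X(x,y)|\le Y_is_i+\eta\big(g_\rho(x)+g_\rho(y)\big)\quad\text{for all $i$-pairs.}
\end{equation}
We claim that $Y_i$ has moments of all orders, uniformly in $i$ and $\xi'$.

For $\lambda\ge1$, consider the $i$-pairs with both points in the convex set $U=\{g\le2t_{i+1},\,g_\rho\le\lambda s_i\}$. By \eqref{sub}, $v=y-x$ satisfies $g_\rho(v)\le C\lambda s_i$. Using \eqref{harnack} in both directions,
\[
c\lambda^{-C}s_i\le s_{\hat v}(g(v))\le C\lambda^\beta s_i .
\]
By \eqref{engulf}, the cap associated with $v$ contains $c\lambda^{-C}U$. So $C\lambda^C$ applications of Proposition \ref{reg}(iv) cover all these pairs. The probability that one of them has $|X|>\eta\lambda s_i/2$ is at most $C\lambda^C\exp(-c\lambda^{1-\beta})$. Summing over dyadic $\lambda$ proves the claim.

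Outside an event of probability $Ce^{-t_i^c}$, the geodesics of all $i$-pairs stay in the annulus $\{t_i/4\le g\le4t_{i+1}\}$. Indeed, by \eqref{KA}, up to its first exit such a geodesic satisfies $g(p-x)+g(y-p)\le g(y-x)+o(t_i)$. This gives $g(p)\le3t_{i+1}$ and $g(p)\ge\rho\cdot p\ge\rho\cdot x-g_\rho(y-x)-o(t_i)\ge t_i/3$.

We may therefore redefine $Y_i$ using only paths in the annulus. The moment bounds persist, \eqref{Y} holds a.s. for all $i\ge i_0(\omega)$ and all $\xi'$, and the $Y_i$ with $i$ of a given parity are independent.

\medskip\noindent\textbf{Step 2: selection of scales.} Let $\nu=\min(\alpha/2,\beta'-\beta)$. We retain $j$ if $Y_i\le Mk^{\nu|i-j|}$ for all $i\le2LJ$. The number of other $j$ is at most
\[
\sum_{i\le2LJ}\mathbf 1_{Y_i>M}\big(1+2\nu^{-1}\log_k(Y_i/M)\big).
\]
Each fixed exponential moment of a summand tends to $1$ as $M\to\infty$. So for $M$ large, the probability that this sum exceeds $J/2$ is summable over $J$ and over the net.

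\medskip\noindent\textbf{Step 3: retained scales are good.} Put $a_i=k^{\beta'(i-j)}$ for $i\ge j$ and $a_i=k^{\alpha(i-j)/2}$ for $i<j$. Then $Y_is_i\le CMs_ja_i$. Let $\gamma$ have direction $\xi$ and let $e_i=g_\rho(\gamma_i)$. By Lemma \ref{straight}, $e_i\le Ct_i^{2/3}$ for $i_0\le i\le Lj$, after increasing $i_0$. Define
\[
\Lambda=\max_{i_0\le i\le Lj}e_i/(s_ja_i).
\]
The ratio at $i=Lj$ is at most $1$ for large $J$. For $i<Lj$, \eqref{engulf} and the first inequality of \eqref{bend} give
\[
e_i\le C_*\big(X(0,\gamma_{i+1})-X(0,\gamma_i)-X(\gamma_i,\gamma_{i+1})+O(1)+2e_{i+1}/k\big),
\]
where $O(1)$ is a finite random constant. Moreover,
\begin{align*}
X(0,\gamma_{i+1})&\le O(1)+\sum_{l=i_0}^{i}X(k^{l-i-1}\gamma_{i+1},k^{l-i}\gamma_{i+1}),\\
X(0,\gamma_i)&\ge-O(1)+\sum_{l=i_0}^{i-1}X(\gamma_l,\gamma_{l+1}).
\end{align*}
Apply \eqref{Y} to each term. The $a_l$ grow geometrically, $a_l/k^l$ decreases, and $s_ja_0\to\infty$. Hence
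\[
\Lambda\le1+2C_*k^{\beta'-1}\Lambda+C_k(M+\eta\Lambda),
\]
with $C_k$ independent of $\eta$. Our choice of $k$ and $\eta$ gives $\Lambda\le C$. Now (1) follows from \eqref{sub} and \eqref{Y}, and it also holds for $i=j-1$.

For $p$ as in (2), \eqref{Y} gives $T_\rho(\gamma_{j-1},p)\ge(1-\eta)g_\rho(p)-Cs_j$ and $T_\rho(p,\gamma_{j+1})\ge-\eta g_\rho(p)-Cs_j$. The sum of these two costs is at most $Cs_j$. This proves (2).
\end{proof}

\subsection{Conclusion}

Fix $x\in\Z^d$ and $\xi_0\in\Sigma$. Let $A$ be one of the events
\begin{align*}
A_1&=\{\D^\infty(x)\text{ is nonempty and has empty interior}\},\\
A_2&=\{\text{one ray with direction $\xi_0$ passes through $x$ and another avoids $x$}\}.
\end{align*}
We prove that $p:=\P(A)$ vanishes. Suppose not. On $A$, choose measurably a ray $\gamma$ through $x$, with direction $\xi_0$ if $A=A_2$. Call its direction $\xi$.

Let $0<\eta<p/4$. By martingale convergence, there are $\theta_0$ and $A_0\in\F_{\theta_0}$ with $\P(A\triangle A_0)<\eta$. Constants below may depend on $p$, but not on $\eta$ or $J$. Take $J$ large, with $t_J>2\theta_0$. There is an event $A_*\subset A\cap A_0$, of probability at least $p/2$, on which Lemma \ref{good} applies to $J$, the bound $|X|\le R^{2/3}$ of \eqref{KA} holds for $R\ge t_J$, and $x$ precedes $\gamma_J$.

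\medskip\noindent\textbf{Step 1: a coarse description of a lucky step.} Let $\Xi_j\subset\Sigma$ be a maximal set whose distinct elements satisfy $t_j\Delta(\zeta,\zeta')\ge s_\zeta(t_j)$. By maximality and \eqref{harnack}, we can assign to $\xi'$ some $\zeta\in\Xi_j$ such that $s_\zeta(t_j)$ and $s_j$ are comparable and $t_j\Delta(\zeta,\xi')\le Cs_j$. By \eqref{engulf}, property (2) of a good scale also holds with $\rho_\zeta$, $s_\zeta(t_j)$ and a constant $C_2$.

Say that a vertex $z$ with $g(z)\in[t_j,2t_j]$ \emph{fits} $\zeta$ if $g_{\rho_\zeta}(z)\le C_2s_\zeta(t_j)$. A given $z$ fits boundedly many $\zeta\in\Xi_j$. Indeed, by \eqref{engulf} and \eqref{harnack}, each of their caps lies in a bounded multiple of any other, and the sets $t_j\zeta+c\,\CC_{\rho_\zeta}(t_j)$ are disjoint for small $c$. It remains to compare volumes.

Suppose that $A_*$ holds and $j$ is good. Cut $\gamma$ into steps, from $\gamma_j$ until $g$ reaches $3t_j/2$, using the slope $\rho_\zeta$ and the level $r=\kappa s_\zeta(t_j)$. By Proposition \ref{reg}(ii), $\ell(2r)\le C\kappa^{1/\beta}t_j$, so there are at least $c\kappa^{-1/\beta}$ steps. The total cost is at most $C_2r/\kappa$. Since $\beta<1$, for a small constant $\kappa$ one of the steps is lucky.

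Let $O_j$ consist of $\zeta$ and the two end tiles of the first lucky step. Set $O_j=*$ if $A_*$ fails or $j$ is not good. By (2) and Proposition \ref{reg}(i)--(ii), $O_j$ has boundedly many values for each $\zeta$.

\medskip\noindent\textbf{Step 2: a scale with bounded information.} For a discrete variable $O$, let $I_j(O)$ be the decrease of its conditional Shannon entropy from $\F_{t_j/2}$ to $\F_{3t_j}$. Put $\xi'=*$ outside $A_*$. Given $\xi'$, the variable $O_j$ has boundedly many values, so $I_j(O_j)\le I_j(\xi')+C$. The time intervals are disjoint, so $\sum_jI_j(\xi')\le CJ$. Also $\sum_j\P(O_j\ne*)\ge pJ/4$. Hence some $j\in[J,2J)$ satisfies
\[
\P(O_j\ne*)\ge p/8\qquad\text{and}\qquad I_j(O_j)\le C .
\]
Let $\iota=\log\big(\P(O_j=o|\F_{3t_j})/\P(O_j=o|\F_{t_j/2})\big)$, evaluated at $o=O_j$. Then $\E\iota=I_j(O_j)$ and $\E e^{-\iota}\le1$, so $\E\iota^+\le C$. By Markov's inequality there is a constant $H$ such that the values $o\ne*$ for which $\{O_j=o\}$ satisfies \eqref{info} have total probability at least $p/16$.

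\medskip\noindent\textbf{Step 3: capture.} Apply Lemma \ref{acc} to each of these events, with $z=\gamma_j$. The section consists of the first vertices with $g\ge t_j$. Take $\eps$ to be a constant so large that $K>4C_1s_j$. This is allowed for large $J$, because $r\ge ct_J^\alpha$. Denote the resulting events by $A'_o$.

On $A'_o$, every ray of $\omega^z$ with direction $\xi$ passes through $z$. Indeed, a ray $\tilde\gamma$ avoiding $z$ would be a ray of $\omega$ with unchanged infection times, by (b). By (c) and (1), the new infection time of $\tilde\gamma_{j+2}$ would however be at most
\[
\tau(\tilde\gamma_j)+T(\tilde\gamma_j,\gamma_{j+1})-K+T(\gamma_{j+1},\tilde\gamma_{j+2})\le\tau(\tilde\gamma_{j+2})+4C_1s_j-K .
\]
Since $z$ is still a descendant of $x$, Lemma \ref{straight} gives $\omega^z\notin A$. By (b), $\omega^z\in A_0$.

\medskip\noindent\textbf{Step 4: recovering $z$.} We define a ray $\gamma^*$, as a function of $\omega^z$ alone, which passes through $z$. If $A=A_2$, take a measurably chosen ray with direction $\xi_0$.

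If $A=A_1$, call a vertex \emph{thick} if its trace has nonempty interior. Traces are closed, so a thick vertex has a thick child. Let $\gamma^*$ go to $x$ and then always to the first thick child. If $\gamma^*$ avoided $z$, it would contain a thick descendant $y$ of $x$ such that all rays through $y$ avoid $z$. These would be rays of $\omega$, by (b), so $x$ would be thick in $\omega$. This is excluded on $A_1$.

In both cases $z=\gamma^*_j(\omega^z)$. Summing (a) over the pairs $(o,z)$ in which $z$ fits the direction of $o$,
\[
\frac{pq}{32}\le\sum_o\P(A'_o)\le C\sum_{(o,z)}\P\big(A_0\setminus A,\ \gamma^*_j=z\big)\le C\eta .
\]
This is false for small $\eta$. Hence $\P(A_1)=\P(A_2)=0$.

\begin{proof}[Proofs of Theorems \ref{main}, \ref{second} and of Corollary \ref{dens}]
Since $\P(A_2)=0$ for all $x$, the ray in a deterministic direction is a.s. unique. This completes Theorem \ref{second}.

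If $\D(x)$ is infinite, its trace is nonempty, so it has nonempty interior. It then meets a fixed countable dense set of directions, in all of which the ray is a.s. unique. Lemma \ref{straight} provides the cone. The traces of the successive vertices of a ray have nonempty interiors and shrink to its direction. This gives the last assertion of Theorem \ref{main}.

By Fubini's theorem, a.s. $\sigma$-almost every direction has a unique ray. A cone around such a direction lies in $\D(x)$ or in its complement, according as the direction belongs to $\D^\infty(x)$ or not. The shape theorem then gives the limit in Corollary \ref{dens}. Finally, the territory of a type is the union of the $\D(x)$ over its initial sites.
\end{proof}

\section{Proof of Lemma \ref{acc}: acceleration}\label{s5}

Write $\int f$ for the sum over $e$ of the integral of $f_e(\theta)\,d\theta$ over the times of $(\theta_1,\theta_2]$ at which the clock of $e$ is running.

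We use Meyer's time change in the following form. If under some law each clock rings a.s., with predictable rate $a_e(\theta)$, then the integrals of the $a_e$ over their running times are independent exponential variables of mean $1$. Indeed, let $N_e(\theta)$ indicate that $e$ has rung and let $R_e(\theta)$ be its integrated rate. For finitely supported $\lambda_e\ge0$, the product $\prod_e(1+\lambda_e)^{N_e}e^{-\lambda_eR_e}$ is a bounded martingale, which identifies the Laplace transform.

\medskip\noindent\textbf{Step 1: the drift.} Let $\Q=\P(\cdot|A)$ and $L_\theta=\P(A|\F_\theta)$. By the likelihood formula for point processes \cite{Jacod}, the clocks have predictable rates $a_e$ under $\Q$. Moreover, $\Q$-a.s., $L_{\theta_2}/L_{\theta_1}$ equals $\exp(-\int(a-1))$ times the product of the rates at the rings in $(\theta_1,\theta_2]$. The exponential supermartingale associated with $a^{-1/2}$ therefore gives
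\[
\E_\Q\Big[(L_{\theta_2}/L_{\theta_1})^{-1/2}\exp\Big(\tfrac12\int(\sqrt a-1)^2\Big)\Big]\le1 .
\]
With \eqref{info}, we get $\int(\sqrt a-1)^2<H':=H+2\log(10/q)$, except with $\Q$-probability $q/5$.

Put $v=\min\{(a-1)^+,1,1/(2\eps)\}$ and $w=\eps v\le1/2$. Set both to zero outside $(\theta_1,\theta_2]$, after the running integral of $(\sqrt a-1)^2$ reaches $H'$, and after $L$ vanishes.

Under $\Q$, the integrated rates form a configuration $\omega^\circ$ with law $\P$. By Lemma \ref{tile}(ii), with $\Q$-probability at least $q$ the lucky path $\pi$ is heavier by at least $r/8$ in $\omega^\circ$ than in $\omega$. Now $(a-1)^+\le v+C(1+\eps)(\sqrt a-1)^2$ before the stopping, and $r\ge C(1+\eps)H$. So, with $\Q$-probability at least $4q/5$,
\begin{equation}\label{drift}
\int w\,\mathbf 1_{e\in\pi}\ge K .
\end{equation}

\noindent\textbf{Step 2: its cost.} Let $(\mathcal A_z)$ be disjoint predictable sets of pairs (edge, time). Define $\omega^z_e$ by subtracting from $\omega_e$ the integral of $w_e\mathbf 1_{\mathcal A_z}$ over its running time. Let $\Lambda_z$ be the density of the law under which the rates are $1-w\mathbf 1_{\mathcal A_z}$. It exists and is positive, because $w\le1/2$ and $\int w^2$ is bounded. By the time change,
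\[
\E[\Lambda_z;\ \omega^z\in E]=\P(E).
\]
Let $f=v+\eps v^2$, and let $M_z$ be the $\Q$-compensated sum of $f$ over the rings in $\mathcal A_z$. We have $-\log(1-w)\le\eps f$ and $fa-v\le C(1+\eps)(\sqrt a-1)^2$. Hence
\[
-\log\Lambda_z\le\eps\big(M_z+C(1+\eps)H'\big).
\]
The process $U=1+\sum_z(\cosh M_z-1)$ has $\Q$-drift at most $CU\sum_ef_e^2a_e$, because $f$ is bounded and the sets are disjoint. Since $\int f^2a\le CH'$, the supermartingale inequality gives $\sup_zM_z\le CH$, except with $\Q$-probability $q/10$. Let $A'$ be the part of $A$ on which this bound and \eqref{drift} hold. This proves (a), for any choice of the $\mathcal A_z$.

\medskip\noindent\textbf{Step 3: the active sets.} We construct $\mathcal A_z$ forward in time. Let $\tau'_\theta$ be the distance from $S$ along edges which have already rung, with their reduced weights. Let $\alpha'_e$ be the age of a running edge $e$, minus the reduction it has received so far. If $x$ is its tail, put
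\[
G_e=\tau'_\theta(x)+\alpha'_e-\theta+K .
\]
The edge is active when $z$ belongs to the section, $x\in\D(z)$ and $G_e>0$. These sets are predictable and disjoint. We claim that at all times
\begin{equation}\label{cap}
G_e\ge0\ \text{for running }e,\qquad\tau'_\theta(p)\ge\tau(p)-K\ \text{for infected }p .
\end{equation}
Between rings, this is preserved by construction. Suppose that $e'=\{x,y\}$, with tail $x$, rings at time $\theta$. Consider a self-avoiding path of rung edges from $S$ to $p$ which uses $e'$.

If it crosses $e'$ from $x$ to $y$, its reduced weight is at least $\theta-K$, since $G_{e'}\ge0$. Otherwise, use $\tau(y)\ge\tau(x)$, $\omega_{e'}=\theta-\tau(x)$ and $w\le1/2$. The reduced weight is then at least
\[
\tau(x)-K+\frac{\theta-\tau(x)}2+\frac{\tau(p)-\tau(x)}2=\frac{\theta+\tau(p)}2-K .
\]
An edge $e$ running from $p$ has $\alpha'_e\ge(\theta-\tau(p))/2$. So \eqref{cap} persists in both cases.

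Along a branch of $\D(z)$, the advance grows at least at rate $w$ until it reaches $K$. With \eqref{drift} and \eqref{cap}, this proves (c).

Finally, consider the first modified edge on a geodesic of $\omega^z$ from $S$. The preceding part is a geodesic of $\omega$, since $\omega^z\le\omega$. It must end at the tail of that edge, as otherwise the tail would be reached later than in $\omega$. So it passes through $z$. This proves (b).\qed

\medskip
Steps 1 and 2 also apply when the clocks of finitely many edges all start at time $0$, with a single set $\mathcal A$ containing everything. This gives the following variant.

\begin{lemma}\label{static}
Suppose that a finite region contains a lucky path from $Q$ to $Q'$ with probability at least $e^{-H}$, where $H\ge1$. If $\lambda\ge1$ and $r\ge C_\lambda H$, then it contains a path of cost at most $-\lambda r$ with probability at least $e^{-C_\lambda H}$.
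\end{lemma}

\begin{proof}
A lucky path costs at most $r/4$. Take $\eps=16(\lambda+1)$.
\end{proof}

\section{Proof of Proposition \ref{reg}(i): uniformity in the slope and the level}\label{s6}

From now on $S=\{0\}$.

\subsection{A dichotomy}

\begin{lemma}\label{dich}
Fix $\rho$, $\delta$ and $r$. Let $E\ge10$ bound the number of tiles meeting any translate of $2W(2r)$. At least one of the following holds.
\begin{itemize}
\item[(I)] For every $\lambda\ge1$ with $r\ge C_\lambda\log E$, with probability at least $E^{-C_\lambda}$ some path inside $2W(2r)$ costs at most $-\lambda r$.
\item[(II)] For every $k\ge100$, with probability at least $1-e^{-k}$, every self-avoiding path starting in $W(2r)$ and having $k'\ge k$ steps costs at least $k'r/10$.
\end{itemize}
Property (II) implies
\begin{equation}\label{incl}
\{g_\rho\le r/20\}+3x^*\subset\conv\Gamma(2r),\qquad\text{and so}\qquad\{g_\rho\le r/20\}\subset W(2r).
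\end{equation}
There is $L=E^C$ such that (II) holds whenever
\begin{equation}\label{crit}
\rho=(1-r/t)\rho_1,\qquad\rho_1\in\B,\qquad2L\le r\le t/2,\qquad\ell_{\rho_1}(r/L)\ge t .
\end{equation}
\end{lemma}

\begin{proof}
For tiles $Q\ni x$ and $Q'$, consider the decreasing event that $[x]+2W(2r)$ contains a lucky path from $Q$ to $Q'$. If one such event has probability at least $E^{-100}$, Lemma \ref{static} gives (I).

Otherwise, observe that a path with $k'\ge100$ steps and cost less than $k'r/10$ has at least $k'/20$ lucky steps. Its steps are edge-disjoint, and their end tiles can be chosen in at most $E^{k'+1}$ ways. By the BK inequality \cite{BK}, the probability of such a path is at most $E^{k'+1}2^{k'}E^{-5k'}\le e^{-2k'}$. This is (II).

If $g_\rho(x)\le r/20$, then (II) implies that the geodesic from $0$ to $kx$ has fewer than $k$ steps, with probability tending to $1$. By Lemma \ref{tile}(i), $\lfloor kx\rfloor+3kx^*$ is then a sum of $k$ elements of $\Gamma(2r)$. Divide by $k$ to get \eqref{incl}.

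Under \eqref{crit}, we have $\ell_\rho(2r)\le2t$ and $Z_\rho\le Z_{\rho_1}$. If (I) held, \eqref{gain} would give $\P(Z_{\rho_1}(Ct)\ge r)\ge E^{-C'}$. By Lemma \ref{basic}(iii) this probability is at most $C/L$, a contradiction when $L$ is a high enough power of $E$.
\end{proof}

\subsection{Locating an acceleration}

This subsection is deterministic. Let $m$ be a large integer, $b=m^5$ and $N=b^m$. Fix $M\ge K>0$ and $\Theta>0$, and let $\Theta'=e^{-m^3}\Theta$.

Consider a geodesic from $0$ with successive distinguished vertices $z_0=0,z_1,\dots$. Write $\theta_i=\tau(z_i)$ and $F(p)=T_\rho(0,p)$. The \emph{scales} are the numbers $h=b^j$, $2\le j\le m-3$. Let $\mu_{i,h}$ be the minimum of $F$ on the geodesic between $z_{i-b^2h}$ and $z_i$. A condition involving an undefined vertex is taken to fail.

An index $i<N$ is $h$-\emph{marked} if $|\mu_{i,h}|\le M$, $\theta_i\le\Theta$, $\theta_i-\theta_{i-bh}\ge\Theta'$, and some vertex $p$ after $z_i$ satisfies
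\[
F(p)\le\mu_{i,h}-K/2,\qquad\tau(p)-\theta_i\le\theta_i-\theta_{i-bh}.
\]
It is \emph{marked} if it is $h$-marked for at least $m/2$ scales.

The geodesic is \emph{tame} if $|F|\le M$ on it, $\theta_N\le\Theta$, and $\theta_{i+b}-\theta_i\ge\Theta'$ for all $i\le N-b$. An index $i\le N-b^2$ is \emph{regular} if
\begin{equation}\label{rc}
\theta_{i+b^2}-\theta_i>2(\theta_{i+1}-\theta_i)
\end{equation}
and if, for at least $m/2$ scales $h$,
\begin{gather}
F(p)\le\mu_{i,h}+K/2\quad\text{for some $p$ between $z_{i+h}$ and $z_{i+3h}$},\label{ra}\\
\theta_{i+3h}-\theta_i\le\theta_i-\theta_{i-bh}.\label{rb}
\end{gather}
Suppose that $i$ is regular on a tame geodesic. Modify the geodesic between $z_i$ and a vertex before $z_{i+b^2}$, so that all later times decrease by $K$. Then $i$ becomes marked, however the distinguished vertices after $z_i$ are chosen.

\begin{lemma}\label{count}
Keep $M/K$ fixed and let $m\to\infty$. Every geodesic has at most $N^{19/20}$ marked indices. Every tame geodesic has $(1-o(1))N$ regular indices.
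\end{lemma}

\begin{proof}
Fix $h$ and a $b$-adic interval of length $b^2h$. Split its $h$-marked indices into boundedly many groups, in each of which $\mu_{i,h}$ varies by at most $K/4$. For a given group, let $p$ be the first vertex after its first member with $F(p)\le\max_i\mu_{i,h}-K/2$. By the definition of $\mu_{i,h}$, the vertex $p$ comes after $z_i$ for every member $i$. Also $\tau(p)-\theta_i\le\theta_i-\theta_{i-bh}$. So members $i\le i'-bh$ satisfy
\[
\Theta\ge\tau(p)-\theta_i\ge\max\big(\Theta',\,2(\tau(p)-\theta_{i'})\big).
\]
A group therefore meets at most $4m^3$ of the $b$ subintervals of length $bh$. All groups together meet a fraction at most $1/m$ of them. Revealing the digits of a uniform index one at a time, we see that it is marked with probability at most $2^mm^{-m/2}\le N^{-1/20}$.

Now let the geodesic be tame. In an interval of length $b^2$, each failure of \eqref{rc} at least halves the time remaining until the end of the interval. So there are at most $b+2m^3$ failures. In an interval of length $bh$, a failure of \eqref{rb} doubles, within $3h$ indices, the time elapsed since its beginning. So there are at most $Cm^3h$ failures.

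For \eqref{ra}, let $\mu^{(j)}(i)$ be the minimum of $F$ on the part of the geodesic indexed by the $b$-adic interval of length $b^j$ containing $i$. We have $\sum_j(\mu^{(j)}-\mu^{(j+3)})\le6M$, with nonnegative terms. Condition \eqref{ra} holds if $[i-b^2h,i+3h]$ lies in one interval of length $b^{j+3}$ and $(\mu^{(j)}-\mu^{(j+3)})(i+2h)\le K/2$. On average over $i$, it thus fails for at most $12M/K+2m/b$ scales. Markov's inequality concludes.
\end{proof}

We shall use the following bound. If $y\in\Gamma(s)$, then with probability at least $3/4$
\begin{equation}\label{prof}
|F|\le Cs\quad\text{on the geodesic from $0$ to $y$.}
\end{equation}
Indeed, $F(p)=T_\rho(0,y)-T_\rho(p,y)$. With high probability $T_\rho(0,y)\le Cs$, and then $T(0,y)\le g(y)+Cs\le\ell(C's)$. Apply Lemma \ref{basic}(iii) from $0$ with slope $\rho$, and from $y$ with slope $-\rho$.

\subsection{The induction}

Put $n=2N^2$. For a suitable $m$, we prove the following statement for all $s$. It gives Proposition \ref{reg}(i).
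\begin{center}
$\mathbf H(s)$: for every slope, $W(s)$ is bounded and $W(2r)\subset nW(r)$ for $2\le r\le s/2$.
\end{center}

\noindent\textbf{Initialization.} Let $s=\Lambda\log n$, where $\Lambda$ is any constant. We show that $\Gamma(s)\subset\{|y|_1<N^2\}$ for large $m$. This implies $\mathbf H(s)$, since $W(2)$ contains the $\ell^1$ unit ball. It also bounds $\ell_\rho(2)$.

Suppose that $y\in\Gamma(s)$ and $|y|_1\ge N^2$. Distinguish every $N$-th vertex of the geodesic to $y$. By a union bound over paths, with probability tending to $1$ each of the first $N$ pieces has weight at least $cN$. By \eqref{prof}, the geodesic has this property and is tame with probability at least $1/2$, for $M=Cs$ and $\Theta=CN^2$.

Let $K=\eps s$. If $i$ is regular, multiply the weights between $z_i$ and $z_{i+1}$ by a common factor, so that their sum $\mathsf w$ decreases by $K$. The geodesic is preserved, so this map is injective. It increases the density of the weights, its Jacobian is $(1-K/\mathsf w)^{N-1}\ge e^{-CK}$, and it makes $i$ marked. Summing over $i$, Lemma \ref{count} gives $e^{-CK}N/3\le N^{19/20}$. This is false if $\eps$ is small and $m$ is large.

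\medskip\noindent\textbf{Induction step.} Assume $\mathbf H(s)$, with $s\ge\frac12\Lambda\log n$. It suffices to show that $\Gamma(2s)\subset N^2W(s)$ for every slope. Suppose that $y\in\Gamma(2s)\setminus N^2W(s)$.

Use the tiles of level $r=s/2$. On the geodesic to $y$, let $z_{i+1}$ be the first vertex after $z_i$ with $u(z_i,\cdot)>r$. By Lemma \ref{tile}(i), $z_N$ exists and the geodesic stays in $NW(s)$ until then. Call the piece from $z_i$ to $z_{i+1}$ \emph{cheap} if it costs at most $c_0r$, where $c_0=1/(200C_0)$. Cheap pieces are lucky. Under \eqref{prof}, any $C$ consecutive pieces include a cheap one, and $\theta_N\le\Theta:=CN\ell(s)$.

\medskip\noindent\textbf{Step 1: with probability $1-o(1)$, all cheap pieces before $z_N$ have weight at least $\Theta'$.}
By $\mathbf H(s)$, we may take $E$ and $L$ to be fixed powers of $n$ in Lemma \ref{dich}, for all slopes and all levels up to $r$. Let $k=m^3$ and $r^\circ=r/(10C_0k)$. Note that $\log^2n=o(m^3)$.

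Suppose first that $r^\circ\ge2L$ and $t^\circ:=\ell(r^\circ/L)\ge2r^\circ$. By \eqref{crit}, (II) holds for the slope $\rho^\circ=(1-r^\circ/t^\circ)\rho$ at level $r^\circ$. By \eqref{phi}, $W_{\rho^\circ}(2r^\circ)\supset W(r^\circ/L)$. So, by $\mathbf H(s)$, $NW(s)$ is covered by $e^{C\log^2n}$ lattice translates of this set. With probability $1-o(1)$, the event in (II) holds for all of them.

Suppose that a piece with displacement $v$ has fewer than $k$ steps for $(\rho^\circ,r^\circ)$. Let $x^\circ$ be the vector $x^*$ for these parameters. Lemma \ref{tile}(i) and \eqref{phi} give $\varphi(v+3kx^\circ)\le4kr^\circ$ and $3kx^\circ\in W(\delta r)$. Lemma \ref{box} then gives $u(z_i,z_{i+1})\le4kr^\circ+2C_0\delta r<r$, which is false.

Thus each piece has $\rho^\circ$-cost at least $kr^\circ/10=2c_0r$. A cheap piece therefore has weight at least $t^\circ$. By $\mathbf H(s)$, $t^\circ\ge e^{-C\log^2n}\ell(s)\ge\Theta'$.

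In the remaining case, $\mathbf H(s)$ gives $\ell(s)\le e^{C\log^2n}s$, so $\Theta'\le se^{-m^3/2}$. By Lemma \ref{box}, a piece has $\varphi(v)\ge r/2$, hence at least $r/4$ edges. A union bound over paths bounds the probability of a piece lighter than $\Theta'$ by $(e^{C\log^2n}s)^d(Ce^{-m^3/2})^{r/4}=o(1)$.

\medskip\noindent\textbf{Step 2: the contradiction.} Let $K=\eps r/16$, with $\eps\le1$. With probability at least $1/2$, the geodesic is tame, the conclusion of Step 1 holds, and at least $cN$ indices are both regular and cheap. For such an index $i$, let $l=\lceil\log_2(\theta_{i+1}-\theta_i)\rceil$. This integer has at most $2m^3$ possible values.

Let $z'$ be the last vertex of the geodesic such that $\tau(z')\le\theta_i+2^l$ and the path from $z_i$ to $z'$ is lucky. It exists because $z_{i+1}$ qualifies, and it precedes $z_{i+b^2}$ by \eqref{rc}.

Record $i$, $l$ and the tiles of $z_i$ and $z'$. There are at most $n^C$ records. The probabilities of the events that they occur sum to at least $cN$. Discard the events of probability less than $e^{-H}$, where $H=C'\log n$ is chosen so that this loses at most $1$. The constant $C'$ does not depend on $\Lambda$. So we may fix $\Lambda$ such that Lemma \ref{acc} applies to the remaining events. The section consists of the $i$-th distinguished vertices.

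By (b), (c) and uniqueness of geodesics, the new geodesic to $y$ agrees with the old one before $z_i$ and after $z'$. Its times after $z'$ have decreased by $K$, so $i$ is marked.

Given $i$ and $l$, the new configuration determines $z_i$. It also determines $z'$: this is the last vertex which satisfies the two defining conditions once $K$ is added to its time and to its cost. So it determines the record. Summing (a) and using Lemma \ref{count},
\[
cN\le e^{C\eps H}\cdot2m^3\cdot N^{19/20}.
\]
This is false if $\eps$ is a small constant and $m$ is large. None of these choices depends on $\rho$ or $s$.\qed

\section{Proof of Proposition \ref{reg}(ii)--(iv)}\label{s7}

By (i), the numbers $E$ and $L$ of Lemma \ref{dich} now depend only on $d$ and $\delta$.

\subsection{Growth of fluctuations}

The inequality $\ell(2r)\le C\ell(r)$ gives $s(kt)\ge ck^\alpha s(t)$. We also have $s(kt)\le\lceil k\rceil s(t)$, which we now improve.

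Let $\rho\in\partial\B$. The set $\{g_\rho\le r/20\}$ is unbounded, so \eqref{incl} fails and (I) holds. Taking $r=s(t)/4$ and using \eqref{gain}, we get $\P(Z(Ct)\ge s(t)/4)\ge c$ for large $t$.

By the lower bound on $s(kt)/s(t)$, there is $\eta>0$ with $\E V_u^-\le s(t)/16$ for $u\le\eta t$. Restart when $V$ reaches $s(t)/4$, and wait for the next multiple of $\eta t$. This shows that some deterministic $u\in[\eta t,Ct]$ satisfies
\begin{equation}\label{goodu}
\P\big(V_u\ge c_1s(u)\big)\ge c_1 .
\end{equation}
Since $\E V_u\le0$, the quantity $w(u)=\E V_u^-$ is comparable to $s(u)$ at such times.

Let $u<u'$ both satisfy \eqref{goodu}, and let $k=u'/u$. Bound $V_{u'}^-$ by the sum of the negative parts of the increments of $V$ over intervals of length $u$, plus a remainder. These have conditional means at most $w(u)$ and conditional second moments at most $Cs(u)^2$. Hence $V^-_{u'}\le kw(u)+R$, with $\E|R|\le C\sqrt k\,s(u)$. But $V_{u'}^-$ vanishes with probability at least $c_1$. Therefore
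\[
w(u')\le(1-c_1)kw(u)+C\sqrt k\,s(u)\le(1-c_1/2)\,k\,w(u)
\]
once $k$ exceeds a constant. Iterating with bounded ratios $k$ gives $s(kt)\le Ck^\beta s(t)$ for some $\beta<1$.

Finally, let $r=Ls(t)$ and $\rho^\circ=(1-r/t)\rho$. For large $t$, \eqref{crit} holds, so
\begin{equation}\label{capW}
\CC_\rho(t)\subset\{g_{\rho^\circ}\le2r\}\subset40\,W_{\rho^\circ}(2r)\subset W_\rho(160r).
\end{equation}
Bounded values of $t$ only affect the constants. This proves (ii).

\subsection{The engulfing inequality}

It suffices to prove the following for small $\eta>0$: if $g_\rho,g_{\rho'}\ge\eta g$, and $g_\rho(y),g_{\rho'}(y)\le2\eta$ for some $y\in\Sigma$, then $g_{\rho'}\le Cg_\rho$. Indeed, for $x,y\in\Sigma$, apply this to $(1-\eta)\rho$ and $(1-\eta)\rho'$, with any $\eta>g_\rho(x)+g_\rho(y)+g_{\rho'}(y)$. When $\eta$ cannot be taken small, \eqref{engulf} is trivial.

Let $\bar\rho=(\rho+\rho')/2$. By \eqref{phi},
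\begin{equation}\label{mid}
\Gamma_{\bar\rho}(r)\subset\Gamma_\rho(3r),\qquad|(\rho-\bar\rho)\cdot x|\le g_{\bar\rho}(x).
\end{equation}
Since $g_{\bar\rho}(y)\le2\eta$, we have $\ell_{\bar\rho}(r)\ge r/(3\eta)$ for large $r$. Let $\kappa$ be a small constant, and let $r$ be the first power of $2$ with $\ell_{\bar\rho}(r)\ge\kappa r/\eta$. By (i), $r\to\infty$ as $\eta\to0$, uniformly in the slopes, and $\ell_{\bar\rho}(2r)\le C\kappa r/\eta$. So $ry/(40\eta)\notin W_{\bar\rho}(2r)$. Thus \eqref{incl} fails and (I) holds for $(\bar\rho,r)$.

Write $\rho=(1-\eps)\rho_1$, with $\rho_1\in\partial\B$ and $\eta\le\eps\le2\eta$. By \eqref{phi} and \eqref{mid}, $s_{\rho_1}(\kappa r/\eta)\le6r$. By (ii), for a large constant $\Lambda$ we have $s_{\rho_1}(\Lambda r/\eps)\le\Lambda r/L$. This is \eqref{crit} at level $\Lambda r$. Hence $\{g_\rho\le r\}\subset W_\rho(Cr)$.

Let $g_\rho(x)\le r$, and suppose that $x\notin(4+2d)kW_{\bar\rho}(2r)$. We can then place $k$ disjoint lattice translates of $2W_{\bar\rho}(2r)$ along the segment $[0,x]$. All of them lie in $W_\rho(Cr)$. By \eqref{gain} and Lemma \ref{basic}(iii), with probability at least $1/2$ none of them contains a path of $\rho$-cost at most $-C_3r$. Here $C_3$ does not depend on $k$.

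On the other hand, by \eqref{mid}, the $\rho$-cost and the $\bar\rho$-cost of a path in one translate differ by at most $16r$. By (I) with $\lambda=C_3+16$, each translate independently contains such a path with probability at least $c$. So $(1-c)^k\ge1/2$, and $k$ is bounded.

Thus $x\in CW_{\bar\rho}(2r)$, and \eqref{mid} gives $g_{\rho'}(x)\le Cr$. Homogeneity concludes the proof of (iii). Inequality \eqref{sub}, which used only (iii), is now available.

\subsection{Concentration in a cap}

We may assume that $t=g(v)$ is large. Write $s=s_\rho(t)$, and let $x,y\in c_*(\CC_\rho(t)-\CC_\rho(t))$. For small $c_*$, \eqref{sub} gives $g_\rho(v+y-x)\le Cs$. So it suffices to bound $|T_\rho(x,v+y)|$.

\medskip\noindent\textbf{Lower bound.} Take $r$ and $\rho^\circ$ as in \eqref{capW}, so that $\lfloor x\rfloor\in W_{\rho^\circ}(2r)$. If $T_\rho(x,v+y)\le-\lambda s$, the geodesic has $\rho^\circ$-cost at most $-\lambda s+Cr$. For large $\lambda$, it has negative cost and at least $c\lambda$ steps. By (II), the probability that this occurs for some $x,y$ is at most $e^{-c\lambda}$.

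\medskip\noindent\textbf{Upper bound near the ends.} Let $r_j=2^{-j}\kappa s$, where $\kappa$ is a small constant, and let $j_*$ be the last index with $r_j\ge2$. By (i), for $1\le j\le j_*$ there is a set of at most $C^j$ vertices such that each vertex $x\in W(r_0)$ has an approximation $x^{(j)}$ in it, with $x-x^{(j)}\in W(r_j)$. Put $x^{(0)}=0$, $x^{(j_*+1)}=x$ and
\[
p_j=x^{(j)}-\sum_{i=j}^{j_*}x_{r_i}.
\]
This chain goes from $-\tilde x$ to $x$, where $\tilde x=\sum_ix_{r_i}\in\Gamma(2C_0\kappa s)$. By Lemma \ref{box}, $\varphi(p_{j+1}-p_j)\le C_0r_j$. By Lemma \ref{basic}(i), all links of rank $j$ cost at most $(\lambda+Cj)r_j$, for all $j$, except with probability $Ce^{-c\lambda}$.

So $\max_{x\in W(r_0)}T_\rho(-\tilde x,x)$ has an exponential upper tail at scale $s$. By symmetry, so does $\max_xT_\rho(x,\tilde x)$. By (i) and (ii), our points $\lfloor x\rfloor$ and $\lfloor v+y\rfloor-\lfloor v\rfloor$ lie in $W(r_0)$ if $c_*$ is small.

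\medskip\noindent\textbf{Upper bound in the middle.} By Lemma \ref{basic}(i), it remains to prove $\varphi_\rho(v')\le Cs$, where $v'=\lfloor v\rfloor-2\tilde x$.

Take a large integer $k$ and a small $\delta$. Put $t'=100t/k$, $r=Ls_\rho(t')$ and $\rho^\circ=(1-r/t')\rho$, so that \eqref{incl} holds for $(\rho^\circ,r,\delta)$. Let $x^*$ and $x^\dagger=x_{2(d+1)r}$ refer to the slope $\rho^\circ$. Choose $\kappa$ so small that $2C_0\kappa s<s_\rho(t')$; then $g_{\rho^\circ}(\tilde x)\le2r$. We can write
\[
\frac{v'-x^\dagger}k-3x^*=\frac vk-w,\qquad g_{\rho^\circ}(w)\le C(\delta+1/k)\,r,
\]
with $C$ independent of $k$ and $\delta$. Since $g(v/k)=t'/100$, \eqref{sub} gives $g_{\rho^\circ}(v/k-w)\le r/20$ when $\delta$ and $1/k$ are small enough. By \eqref{incl}, $v'-x^\dagger\in k\conv\Gamma_{\rho^\circ}(2r)$.

By Carath\'eodory's theorem, $v'-x^\dagger$ is a sum of at most $k$ elements of $\Gamma_{\rho^\circ}(2r)$ and one lattice point of $W_{\rho^\circ}(2(d+1)r)$. Lemma \ref{box} absorbs the latter into $x^\dagger$. Hence $\varphi_\rho(v')\le2\varphi_{\rho^\circ}(v')\le Cs$. This proves (iv).\qed

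\begin{thebibliography}{99}\small
\bibitem{Alexander} K.~S. Alexander. Approximation of subadditive functions and convergence rates in limiting-shape results. \emph{Ann. Probab.} 25 (1997).
\bibitem{ABR} S. Armstrong and A. Bou-Rabee. Fluctuation bounds for rotationally invariant first-passage percolation. arXiv:2610.42124.
\bibitem{BSS} R. Basu, V. Sidoravicius and A. Sly. Rotationally invariant first passage percolation: concentration and scaling relations. arXiv:2312.14143.
\bibitem{BK} J. van den Berg and H. Kesten. Inequalities with applications to percolation and reliability. \emph{J. Appl. Probab.} 22 (1985).
\bibitem{Busani} O. Busani. Non-existence of three non-coalescing infinite geodesics with the same direction in the directed landscape. arXiv preprint, 2024.
\bibitem{Coupier} D. Coupier. Multiple geodesics with the same direction. \emph{Electron. Commun. Probab.} 16 (2011).
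\bibitem{CFT} D. Coupier, L. Flammant and V.~C. Tran. Thick trace at infinity for the hyperbolic Radial Spanning Tree. arXiv preprint, 2023.
\bibitem{GM} O. Garet and R. Marchand. Coexistence in two-type first-passage percolation models. \emph{Ann. Appl. Probab.} 15 (2005).
\bibitem{Gouere} J.-B. Gou\'er\'e. Shape of territories in some competing growth models. \emph{Ann. Appl. Probab.} 17 (2007).
\bibitem{GH} C.~E. Guti\'errez and Q. Huang. Geometric properties of the sections of solutions to the Monge--Amp\`ere equation. \emph{Trans. Amer. Math. Soc.} 352 (2000).
\bibitem{HP} O. H\"aggstr\"om and R. Pemantle. First passage percolation and a model for competing spatial growth. \emph{J. Appl. Probab.} 35 (1998).
\bibitem{Hoffman} C. Hoffman. Coexistence for Richardson type competing spatial growth models. \emph{Ann. Appl. Probab.} 15 (2005).
\bibitem{HN} C.~D. Howard and C.~M. Newman. Geodesics and spanning trees for Euclidean first-passage percolation. \emph{Ann. Probab.} 29 (2001).
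\bibitem{Jacod} J. Jacod. Multivariate point processes: predictable projection, Radon--Nikodym derivatives, representation of martingales. \emph{Z. Wahrsch. Verw. Gebiete} 31 (1975).
\bibitem{JRS} C. Janjigian, F. Rassoul-Agha and T. Sepp\"al\"ainen. Geodesics with a common direction in the planar corner growth model. arXiv:2612.13572.
\bibitem{Kesten} H. Kesten. On the speed of convergence in first-passage percolation. \emph{Ann. Appl. Probab.} 3 (1993).
\bibitem{Lehec} J. Lehec. Representation formula for the entropy and functional inequalities. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 49 (2013).
\bibitem{Meyer} P.-A. Meyer. D\'emonstration simplifi\'ee d'un th\'eor\`eme de Knight. \emph{S\'eminaire de Probabilit\'es V} (1971).
\bibitem{Newman} C.~M. Newman. A surface view of first-passage percolation. \emph{Proceedings of the ICM, Z\"urich 1994} (1995).
\bibitem{OpenAI} OpenAI. Strict convexity and differentiability of the planar exponential first-passage limit shape. Preprint, github.com/openai/math, 2026.
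\bibitem{PV} G. Paouris and P. Valettas. A Gaussian small deviation inequality for convex functions. \emph{Ann. Probab.} 46 (2018).
\bibitem{Prekopa} A. Pr\'ekopa. On logarithmic concave measures and functions. \emph{Acta Sci. Math. (Szeged)} 34 (1973).
\end{thebibliography}

\end{document}
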